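\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{df}[thm]{\bf Definition}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\bfseries Proof. }}
\newcommand{\mc}{\mathcal}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\e}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ot}{\otimes}
\newcommand{\td}{\widetilde}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\mathfrak{tr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
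\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Super duality beyond polynomial representations]
{Super duality for all finite-dimensional representations of quantum affine superalgebras of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an affine analogue of the Cheng--Lam super duality that covers every finite-dimensional representation of the quantum affine superalgebra of $\gl_{M|N}$. We construct a monoidal equivalence between parabolic categories $\cO$ for the quantum affine algebras of $\gl_{M+\infty}$ and $\gl_{M|\infty}$. The category for $\gl_{M|N}$ is an explicit Serre quotient of these, and it contains each finite-dimensional module up to a sign twist and a twist by central series. The highest weights and spectral parameters are arbitrary, and $M=N$ is allowed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
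\tableofcontents

\section{Introduction}

\subsection{Super duality for Lie superalgebras}
The super duality of type $A$ was conjectured in \cite{CWZ} and proved by Cheng and Lam \cite{CL}. It is an equivalence between a parabolic BGG category of $\gl_{M+\infty}$ and one of $\gl_{M|\infty}$. After tensoring with a power of the Berezinian, every finite-dimensional integral weight module of $\gl_{M|N}$ is a truncation of an object of the second category. In this way the representation theory of the Lie superalgebra is reduced to that of a Lie algebra. See \cite{CLW} for the orthosymplectic case.

\subsection{The affine problem}
Kwon and Lee \cite{KL} found an affine analogue for {\em polynomial} representations, using the truncation functors of \cite{KY} and affine Schur--Weyl duality. When $M,N>0$, the polynomial representations are a small part of the finite-dimensional ones classified by Zhang \cite{Z14}. They do not include the dual of the vector representation, or the typical modules with a continuous parameter.

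The purpose of this paper is to prove the affine analogue of the whole Cheng--Lam theorem. We work with the RTT form $U(\e)$ of the generalized quantum group attached to a sequence $\e$ of $0$'s and $1$'s. For $\e=(0^n)$ it is the quantum affine algebra of $\gl_n$ at level zero. For $\e=(0^M,1^N)$ it is that of $\gl_{M|N}$, up to a twist by signs (Remark \ref{rem:super}).

\subsection{Duality at infinite rank}
Write $\e=(\eta,p^N)$, where $\eta$ is a finite sequence, $p\in\{0,1\}$ and $1\le N\le\infty$. We call $\eta$ the head and $p^N$ the tail. We introduce a category $\cO(\e)$ of $U(\e)$-modules that are polynomial along the tail, with no condition on the weights of the head (Definition \ref{df:O}). Our first result, Theorem \ref{thm:duality}, is an equivalence of monoidal categories
\[
\mc S:\cO(\eta,0^\infty)\longrightarrow\cO(\eta,1^\infty).
\]
The idea is that a module is a polynomial representation of the quantum group of the tail together with an $L$-operator, and that all the conditions on the $L$-operator can be written inside the category of Hecke algebra modules.

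\subsection{Finite rank}
The main work is to pass to finite rank. The truncation $\tr_N:\cO(\eta,p^\infty)\to\cO(\eta,p^N)$ is exact and monoidal, and we prove that it has a fully faithful left adjoint (Theorem \ref{thm:adjoint}). Thus every object lifts to infinite rank, whether or not it is simple. We then prove that every finite-dimensional $U(\eta,p^N)$-module of type $1$ lies in $\cO(\eta,p^N)$ once its $L$-operators are divided by suitable central series (Theorem \ref{thm:twist}). For a simple module this is a twist by a one-dimensional module, which plays the role of the power of the Berezinian.

For $\eta=(0^M)$ we obtain
\begin{equation*}
\xymatrixcolsep{2.5pc}\xymatrixrowsep{1pc}\xymatrix{
& \cO(0^M,0^\infty)\ar[dl]_{\tr_n}\ar[r]^{\mc S}_{\cong} & \cO(0^M,1^\infty)\ar[dr]^{\tr_N} & \\
\cO(0^M,0^n) & & & \cO(0^M,1^N)}
\end{equation*}
and our main result, Theorem \ref{thm:main}, is the equivalence of monoidal categories
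\begin{equation}\label{eq:intro}
\cO(0^M,0^\infty)/\mc K_N\ \cong\ \cO(0^M,1^N).
\end{equation}
Here $\mc K_N$ consists of the modules whose restriction to the quantum group $U_q(\gl_\infty)$ of the tail has only highest weights $\la$ with $\la_1>N$. The left side of \eqref{eq:intro} involves only the ordinary quantum affine algebra. The right side contains all finite-dimensional modules of the superalgebra, up to the twists above.

\subsection{Applications}
The equivalence \eqref{eq:intro} determines submodules, composition multiplicities, homomorphisms and extensions on the super side, compatibly with tensor products (Corollary \ref{cor:structure}). We describe its effect on simple modules (Proposition \ref{prop:simple}). We also show that in bounded degree the ordinary side can be taken of finite rank (Corollary \ref{cor:finite}). As in \cite{CL}, the modules on the ordinary side are in general infinite-dimensional. Orthosymplectic types are not treated here.

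\subsection{Related work}
For the empty head, Theorem \ref{thm:duality} is the RTT counterpart of the duality in \cite[Section 6]{KL}. Truncation functors were applied to oscillator representations in \cite{KLO,KLO2}, and a theory of $q$-characters for $\gl_{M|N}$ is developed in \cite{Le}. In the rational setting, Lu and Peng \cite{LP} study highest weight modules of shifted super Yangians. Cheng and Wang obtain a super duality for Whittaker modules and certain finite $W$-algebras \cite{CW24}, and the irreducible characters of finite $W$-superalgebras of type $A$ \cite{CW26}. We know of no earlier comparison of monoidal categories that reaches all finite-dimensional modules of the quantum affine superalgebra.

Several ideas below have earlier sources. Writing an action inside the category of polynomial functors follows the curried algebras of Sam and Snowden \cite{SS}. The normalization of the $L$-operator along the tail follows Frenkel and Mukhin \cite{FM}. The Hecke operators in Section \ref{sec:RTT} are those of \cite{GRV}. Theorem \ref{thm:twist} is in the spirit of the polynomiality theorem of Frenkel and Hernandez \cite{FH}.

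\subsection{Organization}
In Section \ref{sec:RTT} we define $U(\e)$ and $\cO(\e)$, and prove a factorization of the RTT algebra by rows and columns. Section \ref{sec:duality} contains the duality at infinite rank. In Section \ref{sec:induction} we construct the adjoint of the truncation. Section \ref{sec:fd} treats finite-dimensional modules, and Section \ref{sec:main} contains the main theorem and its consequences.

\section{Generalized quantum groups in RTT form}\label{sec:RTT}

\subsection{The algebra $U(\e)$}
We use the following notation.
\begin{itemize}
\item[$\bullet$] $\Bbbk$ : an algebraic closure of $\mathbb Q(q)$, and $\om=q-q^{-1}$,
\item[$\bullet$] $\I$ : a linearly ordered set, finite or ordered like the positive integers,
\item[$\bullet$] $\e=(\e_a)_{a\in\I}$ : a sequence with $\e_a\in\{0,1\}$,
\item[$\bullet$] $q_a=q$ if $\e_a=0$ and $q_a=-q^{-1}$ if $\e_a=1$, so that $q_a-q_a^{-1}=\om$,
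\item[$\bullet$] $V$ : the vector space with basis $\{v_a\}_{a\in\I}$,
\item[$\bullet$] $\de(\mathsf P)$ : $1$ if the statement $\mathsf P$ holds, and $0$ otherwise,
\item[$\bullet$] $H_n$ : the Hecke algebra of $\mathfrak S_n$, whose generators satisfy $h_k-h_k^{-1}=\om$.
\end{itemize}
Define $R\in\End(V\ot V)$ by
\[
R(v_a\ot v_a)=q_av_a\ot v_a,\qquad R(v_a\ot v_c)=v_c\ot v_a+\de(a<c)\,\om\, v_a\ot v_c\quad(a\ne c).
\]
The matrix of $R$ is symmetric, and the operators $R_k$ on adjacent factors give an action of $H_n$ on $V^{\ot n}$ (cf.~\cite[Section 6.2]{KL}). Hence $R(u,v)=vR-uR^{-1}$ satisfies
\begin{equation}\label{eq:YB}
\begin{gathered}
R_1(v,w)R_2(u,w)R_1(u,v)=R_2(u,v)R_1(u,w)R_2(v,w),\\
R(u,v)R(v,u)=\pi(u,v):=(qu-q^{-1}v)(qv-q^{-1}u).
\end{gathered}
\end{equation}

\begin{df}{\rm
Let $\A(\e)$ be the algebra generated by the coefficients of series $L^\pm_{ba}(u)\in\A(\e)[[u^{\pm1}]]$ $(a,b\in\I)$ subject to
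\begin{equation}\label{eq:RTT}
R(u,v)T(u,v)=T(v,u)R(u,v),\qquad T(u,v)_{bd,ac}=L_{ba}(u)L_{dc}(v).
\end{equation}
Here each variable carries a sign, which selects $L^+$ or $L^-$, and all four choices of signs are imposed. We write $L(0)=L^+(0)$ and $L(\infty)=L^-(\infty)$ for the constant terms. Let $U(\e)$ be the quotient of $\A(\e)$ by the relations
\begin{equation}\label{eq:tri}
\begin{gathered}
L_{ba}(0)=L_{ab}(\infty)=0\quad(b<a),\\
L_{aa}(0)L_{aa}(\infty)=L_{aa}(\infty)L_{aa}(0)=1.
\end{gathered}
\end{equation}
Put $K_a=L_{aa}(0)$.}
\end{df}

\begin{rem}\label{rem:super}{\rm
For $\e=(0^n)$ this is the usual RTT presentation \cite{DF}. In general it is an RTT version of the generalized quantum group of \cite{KOS,KL}, enlarged by the $\gl_1$-currents. If the term $v_c\ot v_a$ in $R$ is multiplied by $(-1)^{\e_a\e_c}$, then we get the $R$ matrix defining the quantum affine superalgebra in \cite{Z16}. The two matrices are conjugate under the bicharacter $(-1)^{\sum_{a>b}\e_a\e_b\mu_a\nu_b}$. Conjugating $L$-operators in the same way identifies the two monoidal categories of modules graded by the weights at the odd indices.}
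\end{rem}

The relation \eqref{eq:RTT} is equivalent to
\begin{equation}\label{eq:RTT2}
R\,T(u,v)=T(v,u)R+\om u\,\frac{T(v,u)-T(u,v)}{v-u}.
\end{equation}
The last term is a divided difference when the signs agree, and $u/(v-u)$ is a power series when they differ. Taking the $(bd,ac)$-entry, we find the following.
\begin{equation}\label{eq:comm}
\begin{gathered}
\text{If $b\ne d$ and $a\ne c$, then each coefficient of $[L_{da}(u),L_{bc}(v)]$}\\
\text{is a linear combination of coefficients of products $L_{ba}L_{dc}$.}
\end{gathered}
\end{equation}
The constant terms in $u$ give
\begin{equation}\label{eq:const}
R\,T(0,v)=T(v,0)R,\qquad R^{-1}T(\infty,v)=T(v,\infty)R^{-1}.
\end{equation}
With $\rho_{bd}=q_b^{\de_{bd}}$, the first of these reads
\begin{equation}\label{eq:const2}
\begin{split}
\rho_{bd}L_{da}(0)L_{bc}(v)&+\de(b<d)\,\om L_{ba}(0)L_{dc}(v)\\
&=\rho_{ac}L_{bc}(v)L_{da}(0)+\de(a<c)\,\om L_{ba}(v)L_{dc}(0).
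\end{split}
\end{equation}
The second is the same with $0,\rho,\om,<$ replaced by $\infty,\rho^{-1},-\om,>$. In particular, in $U(\e)$ we have
\begin{equation}\label{eq:weight}
K_aL_{bc}(v)K_a^{-1}=q_a^{\de_{ac}-\de_{ab}}L_{bc}(v).
\end{equation}

\subsection{Rows and columns}
For $S,S'\subset\I$, let $\A[S,S']$ be the subalgebra of $\A=\A(\e)$ generated by the coefficients of $L^\pm_{ba}$ with $b\in S$ and $a\in S'$. The relations are homogeneous with respect to the multiset of row indices and the multiset of column indices. So $\A[S,S']$ is presented by these generators and the entries of \eqref{eq:RTT} among them.

\begin{prop}\label{prop:factor}
If $S=S_1\sqcup S_2$, then multiplication gives linear isomorphisms
\[
\A[S_1,S']\ot\A[S_2,S']\cong\A[S,S'],\qquad \A[S',S_1]\ot\A[S',S_2]\cong\A[S',S].
\]
\end{prop}
\pf
The degree $n$ part of the free algebra on our generators is $(V^*)^{\ot n}\ot \mc M^{\ot n}$, where $V^*$ has a basis indexed by the rows, and $\mc M$ has a basis indexed by a column, a sign and a power of $u$. An element of the dual of $\mc M^{\ot n}$ is a row vector $y$ indexed by $\I^n$, whose entries are families of power series in $u_1^{\pm1},\dots,u_n^{\pm1}$, one for each choice of signs. Let $s_k$ exchange $u_k$ and $u_{k+1}$ together with their signs, and put
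\[
h_ky=(s_ky)R_k+\om u_k\,\frac{s_ky-y}{u_{k+1}-u_k}.
\]
Each coefficient of $h_ky$ is a finite combination of coefficients of $y$. Hence $h_k$ is the transpose of an operator on the $k$-th and $(k+1)$-st factors of $\mc M^{\ot n}$.

These operators satisfy the relations of $H_n$. To see this we may pass to fields of fractions. There \eqref{eq:YB} shows that
\[
\td s_ky=(s_ky)\,\frac{R_k(u_k,u_{k+1})}{qu_{k+1}-q^{-1}u_k}
\]
defines a semilinear action of $\mathfrak S_n$, and
\[
h_k=\frac{qu_{k+1}-q^{-1}u_k}{u_{k+1}-u_k}\,\td s_k-\frac{\om u_k}{u_{k+1}-u_k}
\]
is the Demazure--Lusztig operator for this action \cite{Lu}.

By \eqref{eq:RTT2}, the degree $n$ part of $\A$ is therefore $(V^*)^{\ot n}\ot_{H_n}\mc M^{\ot n}$. Let $V^*_S$ be the span of the basis vectors indexed by $S$. The natural map
\[
\bigoplus_{k=0}^n\Big((V_{S_1}^*)^{\ot k}\ot(V_{S_2}^*)^{\ot(n-k)}\Big)\ot_{H_k\ot H_{n-k}}H_n\longrightarrow (V_S^*)^{\ot n}
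\]
is surjective, and so it is bijective by comparing dimensions of weight spaces. Tensoring with $\mc M^{\ot n}$ and keeping the columns in $S'$ gives the first isomorphism. Since $R$ is symmetric and $R(v,u)=uvR(u^{-1},v^{-1})$, the assignment $L^\pm_{ba}(u)\mapsto L^\mp_{ab}(u^{-1})$ is an automorphism of $\A$. This gives the second isomorphism.
\qed

\subsection{The category $\cO(\e)$}
From now on $\e=(\eta,p^N)$, with $\eta$ finite and $1\le N\le\infty$. We number the tail indices by $1,2,\dots$, and write $t$ for the common value of $q_a$ on the tail. A {\em weight} is a finite sum $\mu=\sum\mu_a\de_a$ over the tail indices with $\mu_a\in\Z$, and its {\em degree} is $\sum\mu_a$. We put $\de_a=0$ for $a$ in the head, and grade $\A(\e)$ by giving $L_{ba}$ the weight $\de_a-\de_b$.

We say that a $U(\e)$-module $X$ is {\em polynomial along the tail} if $X=\bigoplus_\mu X_\mu$, where all $\mu_a\ge0$, and $K_a$ acts on $X_\mu$ as $t^{\mu_a}$ for each tail index $a$. By \eqref{eq:weight} such a module is graded. Hence the $L$-operator
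\[
L^\pm(u):V\ot X\longrightarrow X\ot V,\qquad v_a\ot x\longmapsto\sum_bL^\pm_{ba}(u)x\ot v_b,
\]
is given by finite sums even when $N=\infty$. The tensor product $X\ot Y$ has the $L$-operator $(1\ot L_Y)(L_X\ot1)$. For example, by \eqref{eq:YB} the expansions at $0$ and $\infty$ of
\[
L(u)=\frac{R-uzR^{-1}}{1-uz}
\]
define the vector representation $V(z)$, where $z$ is a non-zero scalar or an invertible variable. On $V(z)$ we have
\begin{equation}\label{eq:vector}
L_{aa}(u)v_a=q_a\frac{1-q_a^{-2}uz}{1-uz}\,v_a,\qquad L_{aa}(u)v_c=v_c\quad(c\ne a).
\end{equation}

For a tail index $a$ and a weight $\mu$, consider the following condition.
\begin{itemize}
\item[$({\rm P}_a)$] There is a polynomial $P(u)=1+P_1u+\dots+P_mu^m$ with $m=\mu_a$, with commuting coefficients in $\End(X_\mu)$ and with $P_m$ invertible, such that $L_{aa}^\pm(u)$ act on $X_\mu$ as the expansions of $t^mP(t^{-2}u)/P(u)$.
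\end{itemize}
For $m=0$ it says that $L^\pm_{aa}(u)=1$ on $X_\mu$.

\begin{df}\label{df:O}{\rm
Let $\cO(\e)$ be the category of $U(\e)$-modules $X$ that are polynomial along the tail, have $\dim X_\mu<\infty$ for all $\mu$, and satisfy the following.
\begin{itemize}
\item[(1)] If $N<\infty$, then $({\rm P}_N)$ holds on every $X_\mu$.
\item[(2)] If $N=\infty$, then $L^\pm_{ww}(u)=1$ on $X_\mu$ for each tail index $w$ with $\mu_w=0$.
\end{itemize}}
\end{df}

The coefficients of $P$ are polynomials in those of $t^{-m}L^+_{aa}(u)$. So $\cO(\e)$ is closed under subquotients, and it is an abelian category. For $N=\infty$ it is clearly closed under tensor products. For $N<\infty$ this will follow from Theorem \ref{thm:adjoint}.

\begin{lem}\label{lem:vacuum}
Let $w$ be a tail index and let $X$ be a graded $\A(\e)$-module all of whose weights satisfy $\mu_w\ge0$. On $X^{(w)}=\bigoplus_{\mu_w=0}X_\mu$ we have $L_{wc}=0$ for $c\ne w$. The $L_{bc}$ with $b,c\ne w$ preserve $X^{(w)}$ and commute there with $L_{ww}$.
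\end{lem}
\pf Only the commutation does not follow from the grading. It follows from \eqref{eq:comm} with $a=d=w$, since $L_{bw}L_{wc}=0$ on $X^{(w)}$.
\qed\vskip 2mm

The next lemma restates a result of Chari and Pressley on integrable modules.

\begin{lem}\label{lem:CP}
Let $X$ be polynomial along the tail, and let $a<w$ be tail indices. Suppose that $\mu_w=0$ and $L^\pm_{ww}(u)=1$ on $X_\mu$. Then
\begin{itemize}
\item[(1)] $({\rm P}_a)$ holds on $X_\mu$,
\item[(2)] if $\dim X_\mu<\infty$, then $f(v)\big(L_{aw}^+(v)-L_{aw}^-(v)\big)X_\mu=0$ for some non-zero $f\in\Bbbk[v]$.
\end{itemize}
\end{lem}
\pf
The entries with indices in $\{a,w\}$ satisfy the RTT relations of the quantum loop algebra of $\gl_2$ with parameter $t$. By the Gauss decomposition \cite{DF}, the series
\[
L_{ww}^{-1}L_{wa},\qquad L_{aw}L_{ww}^{-1},\qquad (L_{aa}-L_{aw}L_{ww}^{-1}L_{wa})L_{ww}^{-1}
\]
give the Drinfeld currents $x^+,x^-,\psi^\pm$ of $U_t({\rm L}\mathfrak{sl}_2)$, up to normalization. On $X_\mu$ we have $x^+=0$ and $\psi^\pm=L_{aa}^\pm$, and $x^-$ is proportional to $L^+_{aw}-L^-_{aw}$. Any product of $\mu_a+1$ coefficients of $x^-$ kills $X_\mu$.

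By \cite[Section 4]{CP01}, on such vectors of weight $m$ the series $\psi^\pm(u)$ act as the expansions of $t^mP(t^{-2}u)/P(u)$. Here $P$ is a polynomial of degree $m$, with coefficients in the commutative algebra generated by those of $\psi^\pm$ and with invertible leading coefficient. Moreover $x^-(v)P(cv)$ kills these vectors for some $c\in\Bbbk^\times$. This proves (1), and (2) holds with $f(v)=\det P(cv)$.
\qed\vskip 2mm

For $X\in\cO(\eta,p^\infty)$ and $N<\infty$, let $\tr_NX$ be the sum of the $X_\mu$ with $\mu_w=0$ for all $w>N$. The entries with indices in the head or in $\{1,\dots,N\}$ act on it, and Lemma \ref{lem:CP}(1) shows that $\tr_NX\in\cO(\eta,p^N)$. The functor $\tr_N$ is exact, and it preserves tensor products by Lemma \ref{lem:vacuum}.

\section{Duality at infinite rank}\label{sec:duality}

\subsection{Polynomial representations of the tail}
Let $W_p\subset V$ be the span of the tail vectors for $\e=(\eta,p^\infty)$. The tail blocks of $L(0)$ and $L(\infty)$ satisfy the RTT relations of $U_t(\gl_\infty)$. Let $\mc P_p$ be the category of $U_t(\gl_\infty)$-modules with non-negative weights and finite-dimensional weight spaces. For $X\in\mc P_p$ these two blocks are operators
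\[
\sigma_X^\pm:W_p\ot X\longrightarrow X\ot W_p.
\]
They are natural in $X$, and equal to $R_d^{\pm1}\cdots R_1^{\pm1}$ for $X=W_p^{\ot d}$.

By Jimbo's duality \cite{Ji}, the functor $(X_d)_{d\ge0}\mapsto\bigoplus_dW_p^{\ot d}\ot_{H_d}X_d$ is a monoidal equivalence to $\mc P_p$ from the category of sequences of finite-dimensional $H_d$-modules with the induction product. The latter category does not depend on $p$. We obtain a monoidal equivalence $\Omega:\mc P_0\to\mc P_1$ with the following properties.
\begin{itemize}
\item[(i)] $\Omega(W_0)=W_1$ and $\Omega(R)=R$. Hence $\Omega(\sigma^\pm_X)=\sigma^\pm_{\Omega X}$.
\item[(ii)] If $\mu$ is {\em multilinear}, that is, all $\mu_a\in\{0,1\}$, then $X_\mu=(\Omega X)_\mu$, naturally in $X$ and compatibly with tensor products.
\item[(iii)] $\Omega$ sends the simple module whose highest weight is a partition $\la$ to the one whose highest weight is the conjugate partition.
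\end{itemize}
Property (ii) holds because the formula for $R(v_a\ot v_c)$ with $a\ne c$ does not involve $p$. Property (iii) holds because $t$ runs through the two eigenvalues of the Hecke generators as $p$ varies.

\subsection{The equivalence}

\begin{thm}\label{thm:duality}
For every head $\eta$, there is an equivalence of monoidal categories $\mc S:\cO(\eta,0^\infty)\to\cO(\eta,1^\infty)$ such that $\mc S(X)=\Omega(X)$ as a module over the quantum group of the tail, and $L^\pm_{\mc S(X)}(u)=\Omega(L^\pm_X(u))$.
\end{thm}
\pf
Let $X$ be polynomial along the tail with finite-dimensional weight spaces. Restriction to the tail blocks of $L(0)$ and $L(\infty)$ makes $X$ an object of $\mc P_p$. By \eqref{eq:tri}, this restriction commutes with tensor products. The restriction of $V(1)$ is $V=V_\eta\oplus W_p$, where the span $V_\eta$ of the head vectors is a trivial module.

Since $L(0)=R$ and $L(\infty)=R^{-1}$ on $V(1)$, the relations \eqref{eq:const} say that $L^\pm(v):V\ot X\to X\ot V$ commutes with the action of the constant terms. So its coefficients are morphisms in $\mc P_p$. It follows that such a module is the same as an object $X\in\mc P_p$ with two series $L^\pm(u)$ of morphisms $V\ot X\to X\ot V$ satisfying the following conditions.
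\begin{itemize}
\item[(a)] For all choices of signs,
\[
(1\ot R(u,v))(L(u)\ot1)(1\ot L(v))=(L(v)\ot1)(1\ot L(u))(R(u,v)\ot1).
\]
\item[(b)] The components $W_p\ot X\to X\ot W_p$ of $L(0)$ and $L(\infty)$ are $\sigma^+_X$ and $\sigma^-_X$.
\item[(c)] The component $W_p\ot X\to X\ot V_\eta$ of $L(0)$ and the component $V_\eta\ot X\to X\ot W_p$ of $L(\infty)$ vanish.
\item[(d)] The entries with both indices in the head, which are endomorphisms of $X$ in $\mc P_p$, satisfy \eqref{eq:tri}.
\end{itemize}
A homomorphism of modules is a morphism in $\mc P_p$ commuting with $L^\pm(u)$.

The morphism $R:V\ot V\to V\ot V$ is built from its restriction to $W_p\ot W_p$, from scalars and from unit constraints, by formulas that do not involve $p$. By (i), $\Omega$ therefore transports the data and conditions (a)--(d) for $p=0$ to those for $p=1$. It also respects the formula $L_{X\ot Y}=(1\ot L_Y)(L_X\ot1)$.

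It remains to compare the conditions in Definition \ref{df:O}(2). The space $X^{(w)}$ is a polynomial representation of the quantum group on the tail indices other than $w$. There are infinitely many such indices, so $X^{(w)}$ is generated by its multilinear weight spaces. By Lemma \ref{lem:vacuum}, $L^\pm_{ww}(u)=1$ on $X^{(w)}$ if and only if this holds on these weight spaces. For multilinear $\mu$ with $\mu_w=0$, the action of $L^\pm_{ww}(u)$ on $X_\mu$ is a component of $L^\pm(u)$ on the multilinear weight space $(W_p\ot X)_{\mu+\de_w}$. By (ii) it is unchanged by $\Omega$.
\qed

\section{The adjoint of truncation}\label{sec:induction}

In this section $N<\infty$. Let $\I$ be the index set of $(\eta,p^N)$, let $\K=\{N+1,N+2,\dots\}$, and put $\td\I=\I\sqcup\K$ and $\A=\A(\eta,p^\infty)$. The {\em top layer} of a graded module is the sum of its weight spaces with $\mu_w=0$ for all $w\in\K$. Taking the top layer is exact.

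\subsection{Induced modules}
We call $y$ a {\em vacuum vector} if $L^\pm_{wa}(u)y=\de_{wa}y$ for all $w\in\K$ and $a\in\td\I$. The assignment $L^\pm_{wa}(u)\mapsto\de_{wa}$ respects \eqref{eq:RTT}, and so defines a character $\chi$ of $\A[\K,\td\I]$. By Proposition \ref{prop:factor},
\[
\Delta:=\A\ot_{\A[\K,\td\I]}\chi\cong\A[\I,\td\I]\cong\A[\I,\K]\ot\A[\I,\I].
\]
All weights of $\Delta$ have $\mu_w\ge0$ for $w\in\K$. By Lemma \ref{lem:vacuum}, the elements of $\A[\I,\I]\subset\Delta$ are vacuum vectors. Hence right multiplication by $\A[\I,\I]$ commutes with the action of $\A$. For a graded $\A[\I,\I]$-module $X$, put
\begin{equation}\label{eq:Delta}
\Delta(X)=\Delta\ot_{\A[\I,\I]}X\cong\A[\I,\K]\ot X.
\end{equation}
This module has the following properties.
\begin{itemize}
\item[$(\Delta1)$] Its top layer is $X$, and its weights have $\mu_w\ge0$ for $w\in\K$.
\item[$(\Delta2)$] For $w\in\K$ we have $L^\pm_{ww}(u)=1$ on the weight spaces with $\mu_w=0$.
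\item[$(\Delta3)$] Any $\A[\I,\I]$-linear map from $X$ to the vacuum vectors of an $\A$-module extends uniquely to an $\A$-linear map on $\Delta(X)$.
\end{itemize}
Here $(\Delta2)$ follows from \eqref{eq:Delta} and Lemma \ref{lem:vacuum}.

Now fix $X\in\cO(\eta,p^N)$. We pass to a quotient of $\Delta(X)$ in two steps, neither of which changes the top layer. Let $G^+$ be the span of the $L_{da}(0)$ with $d<a$, and let $G^-$ be the span of the $L_{da}(\infty)$ with $d>a$.

\begin{lem}\label{lem:tri}
The space $G^+\Delta(X)$ is a submodule with zero top layer. The quotient by it is a $U(\eta,p^\infty)$-module, on which $K_a$ acts on the weight $\mu$ as $t^{\mu_a}$ for each tail index $a$.
\end{lem}
\pf
Consider \eqref{eq:const2} with $d<a$. The terms with a factor $\om$ again involve elements of $G^+$, and when \eqref{eq:const2} is applied to one of these terms, no further such term occurs on the same side. Hence $\A G^+=G^+\A$, and similarly $\A G^-=G^-\A$.

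So $G^+\Delta(X)$ is a submodule. If $d<a$ and $a\in\K$, then the image of $L_{da}(0)$ lies in weights with $\mu_a>0$. If $d<a$ and $a\in\I$, then $L_{da}(0)$ preserves all $\mu_w$ with $w\in\K$, and it kills $X$. Thus the top layer of $G^+\Delta(X)$ is zero. Next, $G^-X=0$, because $X$ consists of vacuum vectors and satisfies \eqref{eq:tri}. Hence $G^-\Delta(X)=0$.

On the quotient, \eqref{eq:const2} with $d=a$ gives $L_{aa}(0)L_{bc}(v)=q_a^{\de_{ac}-\de_{ab}}L_{bc}(v)L_{aa}(0)$. The same holds for $L_{aa}(\infty)$ with the inverse scalar. The remaining assertions hold on $X$, and therefore on the whole quotient.
\qed\vskip 2mm

The next lemma is where the condition $({\rm P}_N)$ is used. For a graded space $Y$, write $Y_-=\bigoplus_{\mu_N<0}Y_\mu$.

\begin{lem}\label{lem:negative}
The submodule $\A\,\Delta(X)_-$ has zero top layer.
\end{lem}
\pf
Let $\J=\{N\}\sqcup\K$ and $\J'=\td\I\setminus\J$. Put $\mc B=\A[\J,\J]$ and $Y=\mc BX$. We first reduce the assertion to one about $\mc B$. By Proposition \ref{prop:factor},
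\[
\A=\A[\J',\td\I]\,\A[\J,\td\I],\qquad \A[\J,\td\I]=\mc B\,\A[\J,\J'].
\]
We have $\A[\J,\J']X\subset X$, since $X$ consists of vacuum vectors. So $Y$ is stable under $\A[\J,\td\I]$, and $\Delta(X)=\A[\J',\td\I]Y$. The algebra $\A[\J',\td\I]$ does not decrease $\mu_a$ for any $a\in\J$, and hence $\Delta(X)_-\subset\A Y_-$. The algebra $\A[\J,\J']$ does not increase $\mu_N$, and hence preserves $Y_-$. Therefore
\[
\A\,\Delta(X)_-=\A[\J',\td\I]\,\mc B\,Y_-.
\]
As $\A[\J',\td\I]$ does not decrease $\mu_w$ for $w\in\K$, it suffices to show that $\mc BY_-$ has zero top layer. We may replace $Y$ by $\mc Bx$ for a vector $x\in X_\mu$. Put $m=\mu_N$.

Let $\Lambda$ be the ring of symmetric Laurent polynomials in $z_1,\dots,z_m$, placed in weight $m\de_N$. Let $L_{NN}^\pm(u)$ act on $\Lambda$ by the expansions of
\begin{equation}\label{eq:universal}
\prod_{s=1}^m t\,\frac{1-t^{-2}uz_s}{1-uz_s}.
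\end{equation}
Let $\Delta_\J(\Lambda)$ be the $\mc B$-module obtained by the construction \eqref{eq:Delta} with $\{N\}$ in place of $\I$. By $({\rm P}_N)$, there is an algebra homomorphism $\Lambda\to\End(X_\mu)$ sending $\prod_s(1-uz_s)$ to $P(u)$. By $(\Delta3)$ we get a $\mc B$-linear map $\Delta_\J(\Lambda)\to\Delta(X)$ with $1\mapsto x$. It preserves $\mu_a$ for $a\in\J$. So it is enough to show that $\mc B\,\Delta_\J(\Lambda)_-$ has zero top layer.

Consider the $\mc B$-module $V(z_1)\ot\cdots\ot V(z_m)$ for the index set $\J$, over the ring $\Bbbk[z_1^{\pm1},\dots,z_m^{\pm1}]$. The vector $v_N^{\ot m}$ is a vacuum vector, and by \eqref{eq:vector} the series $L_{NN}(u)$ acts on it as \eqref{eq:universal}. Thus $(\Delta3)$ gives a graded map from $\Delta_\J(\Lambda)$ to this module, which is injective on the top layer $\Lambda$. The target has no weight with $\mu_N<0$. Hence $\mc B\,\Delta_\J(\Lambda)_-$ lies in the kernel, and its top layer is zero.
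\qed

\subsection{The functor $\Ind_N$}
We define
\[
\Ind_NX=\Delta(X)\big/\big(G^+\Delta(X)+\A\,\Delta(X)_-\big).
\]
By the two lemmas, this is a $U(\eta,p^\infty)$-module with top layer $X$.

\begin{prop}\label{prop:inO}
We have $\Ind_NX\in\cO(\eta,p^\infty)$.
\end{prop}
\pf
Put $Y=\Ind_NX$.

{\em Step 1. $Y$ is polynomial along the tail.}
Its weights satisfy $\mu_a\ge0$ for $a\ge N$. By \eqref{eq:Delta} they also satisfy $\mu_a\ge-\sum_{w\in\K}\mu_w$ for $1\le a\le N$. The quantum group $U_t(\gl_N)$ on the indices $1,\dots,N$ preserves $\mu_1+\dots+\mu_N$ and each $\mu_w$ with $w\in\K$. So its Chevalley generators act locally nilpotently, and the set of weights is stable under $\mathfrak S_N$. Hence $\mu_a\ge0$ for all $a$.

{\em Step 2. Definition \ref{df:O}(2) holds.}
For $w\in\K$ this is $(\Delta2)$. If $1\le a\le N$ and $\mu_a=0$, choose $w\in\K$ with $\mu_w=0$ and apply Lemma \ref{lem:CP}(1).

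{\em Step 3. The weight spaces are finite-dimensional.}
Fix a finite set $\K_0\subset\K$. For $b\in\I$ and $w\in\K_0$, put $B_{bw}(v)=L^+_{bw}(v)-L^-_{bw}(v)$. Since $L_{bw}(0)=0$, the coefficients of $B_{bw}$ span those of $L^\pm_{bw}$. Let $Y'$ be the space of $y\in Y$ for which there is a non-zero $f\in\Bbbk[v]$ with $f(v)B_{bw}(v)y=0$ for all such $b$ and $w$. For $y\in Y'$, the coefficients of the $B_{bw}(v)y$ span a finite-dimensional space.

We have $X\subset Y'$. Indeed, the case $b=N$ is Lemma \ref{lem:CP}(2). The case $b<N$ follows from it by the identity
\[
\om K_N^{-1}L^\pm_{bw}(v)=[L_{bN}(\infty),L^\pm_{Nw}(v)],
\]
which is an entry of the second relation in \eqref{eq:const}.

We claim that $Y'$ is stable under the coefficients of the $B_{bw}$. By \eqref{eq:YB} and \eqref{eq:RTT},
\[
\pi(u,v)T(v,u)=R(u,v)T(u,v)R(v,u).
\]
This holds for all signs, so it holds for the matrix $B$ in place of $L$, with rows in $\I$ and columns in $\K_0$. Let $y$ and $f$ be as above. Then each series $B_{bw}(v)B_{b'w'}(u)y$ is killed by $\pi(u,v)f(v)$, and also by $f(u)$. Since $f(q^2v)f(q^{-2}v)$ lies in the ideal generated by $\pi(u,v)$ and $f(u)$, this series is killed by $f(v)f(q^2v)f(q^{-2}v)$. This proves the claim.

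By \eqref{eq:Delta}, each weight space of $Y$ is spanned by the products of a fixed number of coefficients of the $B_{bw}$, for a suitable $\K_0$, applied to finitely many weight spaces of $X$. By induction on the number of factors, it is finite-dimensional.
\qed

\begin{thm}\label{thm:adjoint}
The functor $\Ind_N$ is left adjoint to $\tr_N:\cO(\eta,p^\infty)\to\cO(\eta,p^N)$, and the unit ${\rm id}\to\tr_N\Ind_N$ is an isomorphism. Hence $\Ind_N$ is fully faithful, $\cO(\eta,p^N)$ is closed under tensor products, and $\tr_N$ induces an equivalence of monoidal categories
\[
\cO(\eta,p^\infty)/{\rm Ker}\,\tr_N\cong\cO(\eta,p^N).
\]
\end{thm}
\pf
Let $Y\in\cO(\eta,p^\infty)$. The space $\tr_NY$ consists of vacuum vectors. So by $(\Delta3)$, a homomorphism $X\to\tr_NY$ extends uniquely to a graded map $\Delta(X)\to Y$. This map kills $G^+\Delta(X)$ and $\Delta(X)_-$, which gives the adjunction. The unit is an isomorphism since the top layer of $\Ind_NX$ is $X$.

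It follows that $X\ot X'\cong\tr_N(\Ind_NX\ot\Ind_NX')$ lies in $\cO(\eta,p^N)$. Finally, an exact functor with a fully faithful adjoint induces an equivalence on the Serre quotient by its kernel \cite[III.2]{Ga}. The kernel is a tensor ideal because $\tr_N$ is monoidal.
\qed

\section{Finite-dimensional modules}\label{sec:fd}

Let $\e=(\eta,p^N)$ with $N<\infty$. Let $X$ be a finite-dimensional $U(\e)$-module, and let $B\subset\End(X)$ be the image of $U(\e)$.

For tail indices $a$, the operators $K_aK_N^{-1}$ belong to the Cartan part of $U_t(\mathfrak{sl}_N)$. So they are diagonalizable with eigenvalues in $\pm t^\Z$. We say that $X$ is of {\em type $1$} if these eigenvalues lie in $t^\Z$. By \eqref{eq:weight}, $X$ is a direct sum of modules on which the signs are constant. Each summand becomes of type $1$ after multiplying the rows of $L^\pm(u)$ by signs, which is an automorphism of $U(\e)$.

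Let $z^\pm(u)\in B[[u^{\pm1}]]$ be series with coefficients in the center of $B$ and with $z^+(0)z^-(\infty)=1$. Then $z^\pm(u)^{-1}L^\pm(u)$ is another $U(\e)$-module structure on $X$, which we call a {\em central twist} of $X$. If $X$ is simple, this is a tensor product with a one-dimensional module. In general it changes only the action of the $\gl_1$-currents, since the Drinfeld currents of the $\mathfrak{sl}$-part are ratios of quasi-determinants of $L^\pm(u)$.

\begin{thm}\label{thm:twist}
Every finite-dimensional $U(\e)$-module of type $1$ has a central twist in $\cO(\e)$.
\end{thm}
\pf
{\em Step 1. Commutation with $L_{NN}$.}
Put $A^\pm(u)=L^\pm_{NN}(u)$. The $(NN,NN)$-entry of \eqref{eq:RTT} shows that the coefficients of $A^\pm$ commute. For $b,c<N$, put
\[
E^\pm_b=L^\pm_{bN}(A^\pm)^{-1},\qquad F^\pm_c=(A^\pm)^{-1}L^\pm_{Nc},\qquad D^\pm_{bc}=L^\pm_{bc}-E^\pm_bA^\pm F^\pm_c.
\]
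Let $E_b=E_b^+-E_b^-$ and $F_c=F_c^+-F_c^-$. By \eqref{eq:tri} we have $E_b^+(0)=F_c^-(\infty)=0$. Hence $B$ is generated by the coefficients of $A^\pm$, $D^\pm_{bc}$, $E_b$ and $F_c$.

The matrix $(D_{bc})$ is the inverse of the corresponding block of $L^{-1}$. Let $R'$ be $R(u,v)$ followed by the flip. Then \eqref{eq:RTT} gives $L_2(v)^{-1}R'L_1(u)=L_1(u)R'L_2(v)^{-1}$. The $(Nb,Nc)$-entry of this identity is $(v-u)[A(u),(L(v)^{-1})_{bc}]=0$. So $A$ commutes with $D_{bc}$.

The $(bN,NN)$-entry and the $(NN,Nc)$-entry of \eqref{eq:RTT} give, for all signs,
\begin{align*}
(v-u)A(u)E^\pm_b(v)A(u)^{-1}&=(tv-t^{-1}u)E^\pm_b(v)-\om vE^{\bullet}_b(u),\\
(v-u)A(u)^{-1}F^\pm_c(v)A(u)&=(tv-t^{-1}u)F^\pm_c(v)-\om uF^{\bullet}_c(u),
\end{align*}
where $\bullet$ is the sign carried by $u$. Subtracting the two signs of $v$, we obtain
\begin{equation}\label{eq:AE}
A(u)E_b(v)A(u)^{-1}=\varphi E_b(v),\quad A(u)^{-1}F_c(v)A(u)=\varphi F_c(v),\quad \varphi=t\,\frac{1-t^{-2}u/v}{1-u/v},
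\end{equation}
where $\varphi$ is expanded in $u^{\pm1}$. Define commuting elements $p_r\in B$ for $r\ne0$ by
\[
A^\pm(u)=K_N^{\pm1}\exp\Big(\sum_{r>0}\frac{1-t^{\mp2r}}{r}\,p_{\pm r}u^{\pm r}\Big).
\]
Choose representatives of $\Bbbk^\times/t^\Z$. Let $p_0$ act as the integer $m$ on the generalized eigenspace of $K_N$ whose eigenvalue is $t^m$ times a representative. Then $p_0$ is a polynomial in $K_N$, and $K_Nt^{-p_0}$ is central by \eqref{eq:AE}.

Let $p:\Bbbk[s^{\pm1}]\to B$ be the linear map with $p(s^r)=p_r$. Taking logarithms in \eqref{eq:AE}, we find
\begin{equation}\label{eq:p}
[p(g),E_b(v)]=g(v^{-1})E_b(v),\qquad [p(g),F_c(v)]=-g(v^{-1})F_c(v),
\end{equation}
while $p(g)$ commutes with $A^\pm$ and $D^\pm_{bc}$.

{\em Step 2. The map $p$ modulo the center.}
Since $B$ is finite-dimensional, $p(f)=0$ for some $f\ne0$. By \eqref{eq:p}, $p(g)$ is central for every multiple $g$ of $f$. Replacing $f$ by a multiple, we may assume that $p(g)$ is central whenever $g$ is divisible by $f=\prod_{\sigma\in\Sigma}(s-\sigma)^n$, where $n\ge1$ and $\Sigma\subset\Bbbk^\times$ is finite and non-empty.

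For $\sigma\in\Sigma$ and $0\le k<n$, choose $g_{\sigma,k}$ congruent to $(s-\sigma)^k$ modulo $(s-\sigma)^n$, and to $0$ modulo the other factors of $f$. Put $y_{\sigma,k}=p(g_{\sigma,k})$.

If $k\ge1$, then $g_{\sigma,k}$ is nilpotent modulo $f$. By \eqref{eq:p}, the derivation $\ad y_{\sigma,k}$ is nilpotent on the generators, and hence on $B$. So the semisimple part of $y_{\sigma,k}$ is central. Let $y'_{\sigma,k}$ be its nilpotent part.

The element $g_{\sigma,0}$ is idempotent modulo $f$. So $\ad y_{\sigma,0}$ is diagonalizable on the span of the generators, with eigenvalues in $\{0,\pm1\}$. Hence it is diagonalizable on $B$ with integer eigenvalues. It follows that the nilpotent part of $y_{\sigma,0}$ is central, and that $B$ preserves the classes of its eigenvalues modulo $\Z$. Thus there is a diagonalizable $y'_{\sigma,0}\in\Bbbk[y_{\sigma,0}]$ with integer eigenvalues such that $y_{\sigma,0}-y'_{\sigma,0}$ is central. Adding a constant, we may assume that these eigenvalues are at least $n\dim X$.

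By Taylor's formula, the linear map
\[
p'(g)=\sum_{\sigma,k}\frac{g^{(k)}(\sigma)}{k!}\,y'_{\sigma,k}
\]
differs from $p$ by a map with values in the center of $B$.

{\em Step 3. The polynomial $P$.}
The $y'_{\sigma,k}$ commute with each other. Put $h=p'(1)=\sum_\sigma y'_{\sigma,0}$ and
\[
P(u)=\prod_{\sigma\in\Sigma}(1-\sigma u)^{y'_{\sigma,0}}\exp\Big(\sum_{k=1}^{n-1}\frac{y'_{\sigma,k}}{k!}\,\partial_\sigma^k\log(1-\sigma u)\Big).
\]
The $k$-th derivative here is a constant multiple of $u^k/(1-\sigma u)^k$, and $y'_{\sigma,k}$ is nilpotent for $k\ge1$. So each exponential is a rational function that is regular and invertible at $\infty$. Its only possible pole is at $\sigma^{-1}$, of order less than $n\dim X$. Hence on the $m$-eigenspace of $h$, the function $P(u)$ is a polynomial of degree $m$, with constant term $1$ and invertible leading coefficient.

The expansions of $t^hP(t^{-2}u)/P(u)$ at $0$ and $\infty$ are
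\[
t^{\pm h}\exp\Big(\sum_{r>0}\frac{1-t^{\mp2r}}{r}\,p'(s^{\pm r})u^{\pm r}\Big).
\]
They are equal to $z^\pm(u)^{-1}A^\pm(u)$ for central series $z^\pm(u)$ with $z^+(0)z^-(\infty)=1$.

After the twist by $z^\pm$ we have $K_N=t^h$. As $X$ is of type $1$, it now has a weight decomposition for $U_t(\gl_N)$, with $\mu_N\ge0$. The set of weights is stable under $\mathfrak S_N$, so all $\mu_a\ge0$. The coefficients of $P$ commute with the $K_a$, and $({\rm P}_N)$ holds by construction.
\qed

\section{Super duality}\label{sec:main}

\subsection{The main theorem}
Fix $M\ge0$ and $1\le N<\infty$. The category $\cO(0^M,0^\infty)$ consists of modules over the ordinary quantum affine algebra of $\gl_{M+\infty}$. Each of its objects restricts to a direct sum of simple $U_q(\gl_\infty)$-modules $V(\la)$, where $\la$ runs over partitions.

Let $\mc K_N$ be the full subcategory of objects having no summand $V(\la)$ with $\la_1\le N$. Let $\mc F_N$ be the full subcategory of objects having only finitely many such summands. Put
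\[
\Phi=\tr_N\circ\mc S:\cO(0^M,0^\infty)\longrightarrow\cO(0^M,1^N),\qquad \Psi=\mc S^{-1}\circ\Ind_N.
\]

\begin{thm}\label{thm:main}\mbox{}
\begin{itemize}
\item[(1)] The functor $\Phi$ is exact and monoidal, and $\Psi$ is a fully faithful left adjoint of it.
\item[(2)] It induces an equivalence of monoidal categories
\[
\cO(0^M,0^\infty)/\mc K_N\cong\cO(0^M,1^N),
\]
under which $\mc F_N/\mc K_N$ corresponds to the finite-dimensional objects.
\item[(3)] Every finite-dimensional $U(0^M,1^N)$-module of type $1$ is a central twist of $\Phi(Z)$ for some $Z\in\mc F_N$, where the twisting series take values in a commutative algebra of endomorphisms of $\Phi(Z)$.
\end{itemize}
\end{thm}
\pf
Part (1) follows from Theorems \ref{thm:duality} and \ref{thm:adjoint}. By property (iii) of $\Omega$, the functor $\tr_N\circ\Omega$ kills $V(\la)$ exactly when the conjugate of $\la$ has more than $N$ parts, that is, when $\la_1>N$. Otherwise it gives a non-zero finite-dimensional space. So ${\rm Ker}\,\Phi=\mc K_N$, and $\Phi(Z)$ is finite-dimensional if and only if $Z\in\mc F_N$. This proves (2). Part (3) follows from (2) and Theorem \ref{thm:twist}.
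\qed

\subsection{Structure of modules and tensor products}

\begin{cor}\label{cor:structure}
Let $Y\in\cO(0^M,1^N)$ and $Z\in\cO(0^M,0^\infty)$.
\begin{itemize}
\item[(1)] If $X\in\cO(0^M,1^N)$ is simple, then $\Psi(X)$ has a unique simple quotient $\td X$, and $\Phi(\td X)\cong X$. This is a bijection onto the simple objects outside $\mc K_N$.
\item[(2)] Every submodule of $\Phi(Z)$ is of the form $\Phi(Z')$ for a submodule $Z'\subset Z$. If $Z\in\mc F_N$, then $Z$ has a finite filtration whose subquotients are simple or lie in $\mc K_N$, and $\td X$ occurs in it exactly $[\Phi(Z):X]$ times.
\item[(3)] We have $\Hom(Y,\Phi Z)\cong\Hom(\Psi Y,Z)$. If $Z$ has no non-zero submodule in $\mc K_N$, then also $\Ext^1(Y,\Phi Z)\cong\Ext^1(\Psi Y,Z)$, where the extensions are taken in the two categories $\cO$.
\end{itemize}
These statements apply in particular to $Z=\td X_1\ot\cdots\ot\td X_r$, for which $\Phi(Z)\cong X_1\ot\cdots\ot X_r$.
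\end{cor}
\pf
(1) By adjunction, $\Psi(X)$ has no non-zero quotient in $\mc K_N$. As $\Phi\Psi(X)=X$ is simple, every proper submodule of $\Psi(X)$ lies in $\mc K_N$, and so does their sum. Conversely, let $Z$ be simple with $\Phi(Z)\ne0$. A non-zero submodule $Y'\subset\Phi(Z)$ gives a surjection $\Psi(Y')\to Z$. Hence $Y'=\Phi(Z)$ is simple and $Z=\td{Y'}$.

(2) For a submodule $Y'\subset\Phi(Z)$, take $Z'$ to be the image of $\Psi(Y')\to Z$. Apply this to a composition series of $\Phi(Z)$, and use (1) on each subquotient.

(3) The first assertion is the adjunction. If an extension of $\Psi Y$ by $Z$ splits after applying $\Phi$, then it splits by adjunction. Conversely, let $E$ be an extension of $Y$ by $\Phi Z$. The sequence $\Psi\Phi Z\to\Psi E\to\Psi Y\to0$ is exact, and the kernel of the first map lies in $\mc K_N$. By our assumption the counit $\Psi\Phi Z\to Z$ vanishes on this kernel. The pushout is an extension of $\Psi Y$ by $Z$ which $\Phi$ sends to $E$.
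\qed

\subsection{Simple modules}
For a non-zero $X\in\cO(\eta,p^\infty)$, let $X^{\min}$ be the sum of its weight spaces of the smallest degree. The head block and the tail block of $L^\pm(u)$ both act on $X^{\min}$. The entries with row in the tail and column in the head act on it as zero. By \eqref{eq:comm} the two blocks commute there, so $X^{\min}$ is a module over $U(\eta)\ot U(p^\infty)$.

\begin{prop}\label{prop:simple}
Let $X\in\cO(\eta,p^\infty)$ be simple. Then $X^{\min}\cong X_{\rm h}\boxtimes X_{\rm t}$, where $X_{\rm h}$ is a finite-dimensional simple $U(\eta)$-module and $X_{\rm t}$ is a simple object of $\cO(p^\infty)$. The pair $(X_{\rm h},X_{\rm t})$ determines $X$. For $p=0$, the pair attached to $\mc S(X)$ is $(X_{\rm h},\mc S(X_{\rm t}))$.
\end{prop}
\pf
Let $\mathsf h$ and $\mathsf t$ be the sets of head and tail indices. Proposition \ref{prop:factor} gives
\[
\A=\A[\mathsf h,\mathsf t]\,\A[\mathsf h,\mathsf h]\,\A[\mathsf t,\mathsf t]\,\A[\mathsf t,\mathsf h].
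\]
So for any non-zero $Y\in\cO(\eta,p^\infty)$ and any non-zero submodule $Y'\subset Y^{\min}$, we have $(\A Y')^{\min}=Y'$. Hence $X^{\min}$ is simple. It has finite length over $U_t(\gl_\infty)$, so it is an outer tensor product by Schur's lemma.

If $X$ and $X'$ are simple with $X^{\min}\cong X'^{\min}$, then the graph of an isomorphism generates a proper submodule of $X\oplus X'$ that maps onto both factors. So $X\cong X'$. The last assertion follows from the formula for $\mc S$ in Theorem \ref{thm:duality}.
\qed\vskip 2mm

Thus super duality keeps the head of a simple module, and acts on its tail by the duality for polynomial representations.

\subsection{Ordinary quantum affine algebras of finite rank}

\begin{cor}\label{cor:finite}
Let $n>d\ge0$. The functor $\tr_n\circ\Psi:\cO(0^M,1^N)\to\cO(0^M,0^n)$ is fully faithful on the modules whose weights have degree at most $d$.
\end{cor}
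\pf
Let $X$ be such a module and put $Z=\Psi X$. It suffices to show that the counit $\Ind_n\tr_nZ\to Z$ is an isomorphism. Its kernel $K$ and cokernel $C$ are killed by $\tr_n$. So their weights have degree greater than $n$, and the same holds for $\Phi K$ and $\Phi C$. Hence $\Hom(Z,C)=\Hom(X,\Phi C)=0$, and $C=0$.

Apply $\Phi$ to $0\to K\to\Ind_n\tr_nZ\to Z\to0$. We get an extension of $X$, in degrees at most $d$, by $\Phi K$, in degrees at least $d+2$. The generators change the degree by at most one, so this extension splits. By adjunction the original sequence splits. Then $K$ is a quotient of $\Ind_n\tr_nZ$ with $\tr_nK=0$, and so $K=0$.
\qed

{\small
\begin{thebibliography}{KLO2}

\bibitem[CP]{CP01}
V. Chari, A. Pressley, {\em Weyl modules for classical and quantum affine algebras}, Represent. Theory \textbf{5} (2001) 191--223.

\bibitem[CL]{CL}
S.-J. Cheng, N. Lam, {\em Irreducible characters of general linear superalgebra and super duality}, Comm. Math. Phys. \textbf{298} (2010) 645--672.

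\bibitem[CLW]{CLW}
S.-J. Cheng, N. Lam, W. Wang, {\em Super duality and irreducible characters of ortho-symplectic Lie superalgebras}, Invent. Math. \textbf{183} (2011) 189--224.

\bibitem[CW1]{CW24}
S.-J. Cheng, W. Wang, {\em Super duality for Whittaker modules and finite $W$-algebras}, preprint (2024).

\bibitem[CW2]{CW26}
S.-J. Cheng, W. Wang, {\em Simple character formulas for finite $W$-superalgebras of type $A$}, preprint (2026), arXiv:2603.01373.

\bibitem[CWZ]{CWZ}
S.-J. Cheng, W. Wang, R. B. Zhang, {\em Super duality and Kazhdan--Lusztig polynomials}, Trans. Amer. Math. Soc. \textbf{360} (2008) 5883--5924.

\bibitem[DF]{DF}
J. Ding, I. B. Frenkel, {\em Isomorphism of two realizations of quantum affine algebra $U_q(\widehat{\gl(n)})$}, Comm. Math. Phys. \textbf{156} (1993) 277--300.

\bibitem[FH]{FH}
E. Frenkel, D. Hernandez, {\em Baxter's relations and spectra of quantum integrable models}, Duke Math. J. \textbf{164} (2015) 2407--2460.

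\bibitem[FM]{FM}
E. Frenkel, E. Mukhin, {\em The Hopf algebra ${\rm Rep}\,U_q\widehat{\gl}_\infty$}, Selecta Math. \textbf{8} (2002) 537--635.

\bibitem[Ga]{Ga}
P. Gabriel, {\em Des cat\'egories ab\'eliennes}, Bull. Soc. Math. France \textbf{90} (1962) 323--448.

\bibitem[GRV]{GRV}
V. Ginzburg, N. Reshetikhin, E. Vasserot, {\em Quantum groups and flag varieties}, Contemp. Math. \textbf{175} (1994) 101--130.

\bibitem[Ji]{Ji}
M. Jimbo, {\em A $q$-analogue of $U(\gl(N+1))$, Hecke algebra, and the Yang--Baxter equation}, Lett. Math. Phys. \textbf{11} (1986) 247--252.

\bibitem[KOS]{KOS}
A. Kuniba, M. Okado, S. Sergeev, {\em Tetrahedron equation and generalized quantum groups}, J. Phys. A \textbf{48} (2015) 304001.

\bibitem[KL]{KL}
J.-H. Kwon, S.-M. Lee, {\em Super duality for quantum affine algebras of type $A$}, Int. Math. Res. Not. (2022) 18446--18525.

\bibitem[KLO1]{KLO}
J.-H. Kwon, S.-M. Lee, M. Okado, {\em Oscillator representations of quantum affine orthosymplectic superalgebras}, Comm. Math. Phys. \textbf{405} (2024).

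\bibitem[KLO2]{KLO2}
J.-H. Kwon, S.-M. Lee, M. Okado, {\em Oscillator representations of quantum affine orthosymplectic superalgebras II}, preprint (2026), arXiv:2610.28249.

\bibitem[KY]{KY}
J.-H. Kwon, J. Yu, {\em $R$-matrix for generalized quantum groups of type $A$}, J. Algebra \textbf{566} (2021) 309--341.

\bibitem[Le]{Le}
S.-M. Lee, {\em On the theory of $q$-characters for quantum affine superalgebras of type $A$}, preprint (2025), arXiv:2512.15897.

\bibitem[LP]{LP}
K. Lu, Y.-N. Peng, {\em Representations of shifted super Yangians and finite $W$-superalgebras of type $A$}, preprint (2026), arXiv:2603.07541.

\bibitem[Lu]{Lu}
G. Lusztig, {\em Equivariant $K$-theory and representations of Hecke algebras}, Proc. Amer. Math. Soc. \textbf{94} (1985) 337--342.

\bibitem[SS]{SS}
S. V. Sam, A. Snowden, {\em The representation theory of Brauer categories II: curried algebra}, preprint (2022).

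\bibitem[Z1]{Z14}
H. Zhang, {\em Representations of quantum affine superalgebras}, Math. Z. \textbf{278} (2014) 663--703.

\bibitem[Z2]{Z16}
H. Zhang, {\em RTT realization of quantum affine superalgebras and tensor products}, Int. Math. Res. Not. (2016) 1126--1157.

\end{thebibliography}}
\end{document}
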